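\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\minpts}{\mathsf{minPts}}
\newcommand{\cd}{\mathsf{cd}}
\newcommand{\hdb}{HDBSCAN$^*$}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}\ }

\title{Parallel Euclidean Minimum Spanning Tree and Hierarchical Spatial Clustering in $O\bigl(n^{2-\sqrt{2/(d+2)}}\bigr)$ Work and Logarithmic Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper gives exact parallel algorithms for the Euclidean minimum spanning tree (EMST) and \hdb{} problems on $n$ points with arbitrary real coordinates in a fixed dimension $d$. Our EMST algorithm takes $O(\log n)$ depth and $O(n^{2-2/s_d+\eps})$ expected work, where
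\[s_d=1+\sqrt{1+2(\sqrt{d+2}-1)^2}<\sqrt{2d+4}.\]
For every $d\ge5$, this improves even the sequential exponent $2-2/(\lceil d/2\rceil+1)$, which dates from 1991. The same bounds hold for \hdb{}, apart from the cost of the nearest-neighbor lists. Our exponent is $2-(\sqrt2+o(1))/\sqrt d$, and the constant $\sqrt2$ cannot be increased without improving the classical exponent for Hopcroft's problem. The algorithms rest on a covering theorem for the negative entries of a low-rank matrix that is mostly nonnegative.
\end{abstract}

\section{Introduction}

This paper concerns two spanning tree problems on $n$ points in $\R^d$. The \emph{Euclidean minimum spanning tree} (EMST) connects the points with the least total length, and determines their single-linkage clustering. The \hdb{} hierarchy of density-based clusters~\cite{Campello} is determined by a minimum spanning tree (MST) for a modified distance, which lengthens edges in sparse regions.

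Wang, Yu, Gu, and Shun~\cite{WYGS} showed that both trees can be computed in $O(n^2)$ work and $O(\log^2n)$ depth. For EMST, they also obtained $O(\log^3n\log^*n)$ depth with the work bound
\[O\bigl(n^{2-2/(\lceil d/2\rceil+1)+\eps}\bigr)\]
of the sequential algorithm of Agarwal, Edelsbrunner, Schwarzkopf, and Welzl~\cite{AESW}. More is known in low dimensions. De Berg et al.~\cite{BGR} solve planar \hdb{} in $O(n\log n)$ expected time for constant $\minpts$. For EMST in three dimensions, Chan and Zheng~\cite{CZ} obtained $O(n^{4/3})$ expected time, and Cheng, Mo, and Ding~\cite{CMD} recently obtained near-linear expected time. For $d\ge4$, we know of no published improvement on the exponent of~\cite{AESW}.

We increase the saving in the exponent from about $4/d$ to about $\sqrt{2/d}$, and at the same time reduce the depth to $O(\log n)$. Table~\ref{tab} compares the exponents. Its last row is a barrier: an EMST algorithm with a smaller exponent would beat the classical exponent for Hopcroft's point--hyperplane incidence problem on real inputs. Our exponent is within $O(1/d)$ of this barrier.

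\begin{table}[h]
\centering
\begin{tabular}{|l|c|c|c|c|c|c|c|}\hline
Dimension & 5 & 6 & 7 & 9 & 14 & 20 & $d\to\infty$\\\hline
Previous~\cite{AESW,WYGS} & 1.5 & 1.5 & 1.6 & 1.667 & 1.75 & 1.819 & $2-(4+o(1))/d$\\
This paper & 1.434 & 1.470 & 1.5 & 1.549 & 1.627 & 1.684 & $2-(\sqrt2+o(1))/\sqrt d$\\
Hopcroft barrier & $4/3$ & $4/3$ & $4/3$ & $3/2$ & $8/5$ & $5/3$ & $2-(\sqrt2+o(1))/\sqrt d$\\\hline
\end{tabular}
\caption{Work exponents for EMST, omitting $\eps$. Upper bounds are rounded up.}\label{tab}
\end{table}

Both problems reduce to finding bichromatic closest pairs. After random sampling, the pairs that remain candidates are the few negative entries of a matrix of rank $d+2$. We show that such entries can be covered cheaply by submatrices, on which the algorithm recurses.

The intuition is as follows. Suppose that the best exponent is $2-2/s$. A nonnegative function that vanishes at a point of a surface also has zero derivative there. Hence, keeping only the rows on which one column nearly vanishes should lower the rank by about $s$, while lowering $s$ by only one. The rank is therefore at least about $s^2/2$. Related ideas appear in Zaj\'{\i}\v{c}ek's description of the singular points of convex functions~\cite{Zaj} and in Perles's problem on neighborly manifolds (see~\cite{KW}). Most of our proof is spent on making this count valid for finite sets with no smoothness and no bound on the coordinates.

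Our contributions are as follows:
\begin{itemize}
\item A parallel EMST algorithm with logarithmic depth and a smaller work exponent in every dimension $d\ge5$ (Theorem~\ref{emst}).
\item The corresponding algorithm for \hdb{} (Theorem~\ref{hdb}).
\item A covering theorem for mostly nonnegative matrices of low rank (Theorem~\ref{cover}).
\end{itemize}
The results are theoretical. The constants come from a compactness argument, and we make no claim about practical performance.

Section~\ref{prelim} gives definitions. Section~\ref{algs} derives the algorithms from the covering theorem, Section~\ref{proof} proves that theorem, and Section~\ref{concl} concludes.

\section{Preliminaries}\label{prelim}

\subsection{Problem Definitions}

The input points are distinct, $d$ is a constant, and $|pq|$ denotes Euclidean distance.

\para{EMST and BCCP} The EMST is an MST of the complete graph with weights $|pq|$. The \emph{bichromatic closest pair} (BCCP) of two point sets $A$ and $B$ minimizes $|ab|$ over $A\times B$.

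\para{\hdb} The \emph{core distance} $\cd(p)$ is the distance from $p$ to its $\minpts$-th nearest input point, counting $p$ itself. The \emph{mutual reachability graph} is the complete graph with weights $d_m(p,q)=\max\{\cd(p),\cd(q),|pq|\}$. We compute its MST. The dendrogram can then be built in $O(n\log n)$ work and polylogarithmic depth~\cite{WYGS,DDGG}.

\para{Hopcroft's Problem} Given two sets of $n$ nonzero vectors in $\R^t$, decide whether a vector of the first is orthogonal to a vector of the second. The classical exponent is $2-2/t$ (see~\cite{CZ}).

\subsection{Parallel Primitives}

We use the work-depth model of~\cite{WYGS}, with unit-cost real arithmetic. In this model the priority concurrent write \textsc{WriteMin} has constant depth. Prefix sums, sorting, and the MST of a graph of size $m$ take $O(m\log m)$ work and $O(\log m)$ depth~\cite{JaJa,AS}. The $k$ nearest neighbors of all points take $O(kn\log n)$ work and $O(\log n)$ depth~\cite{Callahan}. Our algorithms are randomized, and their output is always correct.

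\subsection{Relevant Techniques}

\para{Nets} A \emph{$\gamma$-net} for a probability measure is a set that meets every range of measure greater than $\gamma$. For halfspaces or slabs in a fixed dimension, a sample of $m$ points fails to be a $\gamma$-net with probability $m^{O(1)}e^{-\Omega(\gamma m)}$~\cite{HW}.

\para{Partitions} A hyperplane \emph{crosses} a set if the set has points strictly on both sides of it. We use Matou\v{s}ek's partition theorem~\cite{Mat} in the following form. Consider finitely many points in $\R^D$, with total weight one and individual weights small enough in terms of $r$. They can be divided into at most $r$ classes of weight at most $3/r$, each contained in a polytope with $O(1)$ vertices, so that every hyperplane crosses $O(r^{1-1/D})$ of the polytopes. For $D=0$ there are no crossings. (To allow weights and coincident points, replicate and perturb the points, and put each point in the class of a random copy.)

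\para{Instances and Rectangles} An \emph{instance of rank $N$} consists of finite sets $A$ of \emph{rows} and $B$ of \emph{columns}, with positive probability measures $\mu$ and $\nu$. Each row and column carries a vector in $\R^N$, which we denote by the same letter. Put
\[M(a,b)=\ip ab,\qquad Z=\{(a,b):M(a,b)<0\},\qquad |E|=(\mu\times\nu)(E).\]
For exponents $\alpha,\beta\in(0,1)$, the \emph{cost} of a \emph{rectangle} $R=A'\times B'$ is $c(R)=\mu(A')^\alpha\nu(B')^\beta$. We write
\[x=1-\alpha,\qquad y=1-\beta,\qquad \tau=\frac{\min(\alpha,\beta)}{\sqrt{xy}},\qquad \tau_N=\sqrt{2N}-\sqrt2.\]
Thus $s_d=1+\sqrt{1+\tau_{d+2}^2}$. Orthogonal projection onto a subspace $U$ is denoted by $P_U$.

\section{Parallel EMST and \hdb}\label{algs}

\subsection{Bichromatic Closest Pairs}

Our algorithm relies on the following theorem, which we prove in Section~\ref{proof}.

\begin{theorem}\label{cover}
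Fix $N,\alpha,\beta$ with $\tau>\tau_N$. There is a $q>0$ such that, in every instance of rank $N$, the set $Z$ can be covered by rectangles of total cost $O(|Z|^q\log 2m)$, where $m$ is the number of entries.
\end{theorem}

Let $N=d+2$ and fix $s>s_d$. We give a call on sets of sizes $m$ and $m'$ the \emph{potential}
\[\Phi(m,m')=(mm')^{1-1/s}\exp\Bigl(\tfrac1s\sqrt{\ln^2(m/m')+\Lambda^2}\Bigr),\]
where $\Lambda$ is a large constant. The second factor penalizes unbalanced calls. The potential increases in both arguments and is at least $\max(m,m')$, while $\Phi(m,m)=O(m^{2-2/s})$.

A call on $(A,B)$ performs the following steps. The first two follow the sampling approach of Clarkson and Shor~\cite{CS}.
\begin{enumerate}
\item Draw a sample $S$ of $r_0$ points of $B$, where $r_0$ is a constant. Record the closest pair in $A\times S$, and let $\rho$ be its squared length.
\item Put $\hat a=(|a|^2,a,1)$ and $\hat b=(1,-2b,|b|^2-\rho)$, so that $\ip{\hat a}{\hat b}=|ab|^2-\rho$. Every $\hat a$ lies in the cone $\{v:\ip v{\hat b}\ge0\text{ for all }b\in S\}$, which has $r_0^{O(1)}$ generators. Write each $\hat a$ as a nonnegative combination of generators $v_1(a),\dots,v_N(a)$.
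\item Group the points $a$ by their lists of generators, and the points $b$ by their signs on all generators. There are $r_0^{O(1)}$ groups. A pair of groups is \emph{live} if $\ip{v_i(a)}{\hat b}<0$ for some $i$.
\item Estimate the group sizes within a constant factor. By exhaustive search, cover the live pairs by products of unions of groups, minimizing the estimated total potential. Recurse on these products in parallel.
\end{enumerate}
We return the shortest pair recorded by any call. This is correct because every pair of squared length less than $\rho$ lies in a live pair of groups.

\begin{lemma}\label{potential}
For suitable constants, the expected total potential of the children of a call is at most half of its own potential.
\end{lemma}
\begin{proof}
The derivatives $\alpha_0,\beta_0$ of $\ln\Phi$ with respect to $\ln m,\ln m'$ lie in $[1-2/s,1]$ and sum to $2-2/s$. Choose $s'\in(s_d,s)$. There is a finite list of pairs
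\[\alpha=1-\frac{1+t}{s'},\qquad\beta=1-\frac{1-t}{s'},\qquad |t|<1,\]
one of which always satisfies $\alpha\le\alpha_0$ and $\beta\le\beta_0$. By Cauchy--Schwarz, $|t|+\tau_N\sqrt{1-t^2}\le s_d-1$. So each listed pair has $\tau=(s'-1-|t|)/\sqrt{1-t^2}>\tau_N$.

Suppose that $S$ is an $r_0^{-1/2}$-net for halfspaces on the lifted set $B$. Take the groups, weighted by relative size, as rows and columns. The live pairs are then the union of the negative entries of $N$ instances of rank $N$, each with $|Z|\le r_0^{-1/2}$. By Theorem~\ref{cover}, they have a cover whose cost tends to zero as $r_0$ grows. We may assume that the cover has $r_0^{O(1)}$ rectangles.

Raising every relative side length to at least a small constant $\mu_0$ adds an arbitrarily small amount to this cost. For $\mu',\nu'\in[\mu_0,1]$, Taylor's theorem gives
\[\Phi(\mu'm,\nu'm')\le\Phi(m,m')\,\mu'^{\alpha_0}\nu'^{\beta_0}\exp(\ln^2\mu_0/\Lambda).\]
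Choosing $r_0$, $\mu_0$, and $\Lambda$ in this order makes the potential of the best cover an arbitrarily small fraction of $\Phi(m,m')$. Using estimates loses an absolute constant factor.

If the net or an estimate fails, the children still have total potential at most $r_0^{O(1)}\Phi(m,m')$. The net fails with probability $r_0^{O(1)}e^{-\Omega(\sqrt{r_0})}$, and a constant number of repetitions makes the estimates equally reliable. These events therefore contribute an arbitrarily small fraction as well.
\end{proof}

\begin{theorem}\label{bccp}
For every $\eps>0$, the BCCP of two sets of total size $m\le n$ can be computed in $O(n^\eps m^{2-2/s_d})$ expected work, and in $O(\log n)$ depth with high probability.
\end{theorem}
\begin{proof}
Represent a call by marks on the arrays of one of its ancestors. A \textsc{WriteMin} of random priorities selects a random marked point. The smallest priority in a group, over a constant number of trials, estimates the size of the group. The potential is evaluated up to a constant factor from a table indexed by powers of two. Each call thus has constant depth.

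Every $\lceil\eps'\log n\rceil$ levels, we compact the arrays and reassign processors using prefix sums. A call has $n^{O(\eps')}$ descendants before the next compaction, and its potential bounds its size. By Lemma~\ref{potential}, the expected work is $n^{O(\eps')}\Phi(m,m)$. We take $\eps'$ small and $s$ close to $s_d$.

The expected number of calls at level $t$ is at most $2^{-t}\Phi(n,n)$. With high probability there are therefore $O(\log n)$ levels and $O(1)$ compactions, each of depth $O(\log n)$.
\end{proof}

\subsection{EMST}

We use a version of the cone decomposition of Agarwal et al.~\cite{AESW}. Cover $\R^d\setminus\{0\}$ by finitely many open simplicial cones, each lying within angle $\pi/8$ of an axis. For one cone, the condition that $b-a$ lies in it says that $a$ precedes $b$ in each of $d$ linear coordinates.

Replace each coordinate by its rank, written in binary. For each tuple of $d$ prefixes, let $A$ contain the points whose ranks continue every prefix with $0$, and let $B$ contain those whose ranks continue every prefix with $1$. Over all cones, these pairs $(A,B)$ cover every pair of input points and have total size $O(n\log^dn)$. They can be built by sorting in $O(\log n)$ depth.

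\begin{lemma}\label{cone}
If $a,a'\in A$ and $b,b'\in B$, then $|aa'|$ and $|bb'|$ are less than $\max(|ab|,|a'b'|)$.
\end{lemma}
\begin{proof}
By symmetry, assume that $b$ is at least as far along the axis as $b'$. The vectors $v=b-a$ and $v'=b'-a$ lie in the cone, so $|v'|\le|v|/\cos(\pi/8)<\sqrt2|v|$. Hence $|v-v'|^2\le|v|^2-|v'|(\sqrt2|v|-|v'|)<|v|^2$. Reversing the cone gives the claim for $|aa'|$.
\end{proof}

The algorithm computes the BCCP of every pair $(A,B)$ in parallel, and returns an MST of the resulting edges.

\begin{theorem}\label{emst}
For every fixed $d$ and $\eps>0$, the EMST of $n$ points in $\R^d$ can be computed in $O(n^{2-2/s_d+\eps})$ expected work, and in $O(\log n)$ depth with high probability.
\end{theorem}
\begin{proof}
It suffices to show that any two points $a,b$ are joined by a path of computed edges, each of length at most $|ab|$. We use induction on $|ab|$. Take a pair $(A,B)$ that covers $(a,b)$, and let $(a',b')$ be its BCCP. By Lemma~\ref{cone}, the inductive hypothesis applies to $a,a'$ and to $b',b$. The bounds follow by summing Theorem~\ref{bccp} over the pairs.
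\end{proof}

Since $\tau_{d+2}>1$, we have $s_d<\tau_{d+2}+\sqrt2=\sqrt{2d+4}$. This gives the bound in the title, and shows that $s_d<\lceil d/2\rceil+1$ for $d\ge5$.

\subsection{\hdb}

We first join each point to its $\minpts$ nearest neighbors, which also gives the core distances. For each pair $(A,B)$ above, we then add an edge that minimizes $d_m$ over $A\times B$. We return an MST of these edges under $d_m$.

To find the minimizing edge, let $f(t)$ be the BCCP distance among the points of $A$ and $B$ with core distance at most $t$. We need the minimum of $\max(t,f(t))$ over the core distances $t$. Since $f$ is nonincreasing, a search with $n^{\eps/2}$ parallel probes per round finds it in $O(1)$ rounds.

\begin{theorem}\label{hdb}
For every fixed $d$ and $\eps>0$, an MST of the mutual reachability graph can be computed in $O(n^{2-2/s_d+\eps}+\minpts\cdot n\log n)$ expected work, and in $O(\log n)$ depth with high probability.
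\end{theorem}
\begin{proof}
We show by induction on $|ab|$ that $a$ and $b$ are joined by computed edges of weight at most $d_m(a,b)$. If $|ab|<\max(\cd(a),\cd(b))$, then $(a,b)$ is a nearest-neighbor edge. Otherwise $d_m(a,b)=|ab|$, and the edge $(a',b')$ chosen for a pair covering $(a,b)$ has $d_m(a',b')\le|ab|$. By Lemma~\ref{cone}, the pairs $(a,a')$ and $(b',b)$ are shorter than $(a,b)$. All four core distances are at most $|ab|$, so the induction goes through. The bounds follow from Theorem~\ref{bccp}.
\end{proof}

\subsection{Relationship to Hopcroft's Problem}

We recall the standard squaring reduction (see Erickson~\cite{Erickson}). For $t\ge3$, map a nonzero $u\in\R^t$ to $\phi(u)=uu^{\mathsf T}/|u|^2-I/t$. This lies in a Euclidean space of dimension $t(t+1)/2-1$, and
\[|\phi(u)+\phi(v)|^2=2-\frac4t+\frac{2\ip uv^2}{|u|^2|v|^2}.\]
Hence the shortest bichromatic edge in the EMST of the points $\phi(u)$ and $-\phi(v)$ solves Hopcroft's problem.

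Let $t_d$ be the largest $t$ with $t(t+1)/2-1\le d$. For $d\ge5$, an EMST exponent below $2-2/t_d$ would improve the classical exponent for Hopcroft's problem in $\R^{t_d}$. We have $t_d>\sqrt{2d+4}-3/2>s_d-3/2$, so our exponent exceeds this barrier by $O(1/d)$. Along the dimensions $d=t(t+1)/2-1$, the difference $s_d-t_d$ tends to $3/2-\sqrt2<0.09$.

\section{Covering the Negative Entries}\label{proof}

We prove Theorem~\ref{cover} by induction on the rank. Section~\ref{rich} gives a dual statement, together with a lemma that applies the inductive hypothesis to groups of rows of lower rank. Sections~\ref{limit} and~\ref{local} construct and regularize a limit counterexample. Sections~\ref{spans} and~\ref{tree} find groups of rows whose rank drops by more than the lemma allows.

\subsection{Rich Measures}\label{rich}

For $0<\theta\le1$, call a measure $\pi$ on $A\times B$ \emph{$(\theta,L)$-rich} if there is a measure $\zeta$ of mass at most one such that
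\[\pi(R)\le L\,c(R)^\theta\zeta(R)^{1-\theta}\qquad\text{for all rectangles }R.\]
For pairwise disjoint rectangles, H\"older's inequality then gives
\begin{equation}\label{pack}
\sum_i\pi(R_i)\le L\Bigl(\sum_ic(R_i)\Bigr)^\theta.
\end{equation}
Theorem~\ref{cover} concerns $\theta=1$, but the induction needs the general case.

\begin{theorem}\label{dense}
Let $\tau>\tau_N$ and $0<\theta\le1$. There is a $\delta>0$ such that $|Z|\ge\delta$ in every instance of rank $N$ in which $Z$ supports a $(\theta,1)$-rich probability measure.
\end{theorem}

\begin{lemma}[Splitting]\label{split}
Assume Theorem~\ref{dense} for rank $N'\ge1$, and let $0<q<\sqrt{xy}\,(\tau-\tau_{N'})$. Let $\pi$ be $(\theta,L)$-rich. Let $A_1,\dots,A_J$ be disjoint sets of rows, and let $M'$ be a matrix on $(\bigcup_jA_j)\times B'$ that has rank at most $N'$ on each $A_j\times B'$. Let $E=\{M'<0\}$.
\begin{enumerate}
\item[(a)] We have $\pi(E)=O\bigl(L(J^x|E|^q)^\theta\bigr)$.
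\item[(b)] Suppose that each row has $m$ additional vectors $v_1(a),\dots,v_m(a)\in\R^N$, and that these and the columns have norm at most $2$. Let $E(t)$ consist of the pairs in $E$ with $|\ip{v_i(a)}b|>t$ for all $i$. For $0<\eta<1/2$ and $K\ge9N^2$,
\[\pi(E(K\eta))\le L\cdot2^{O(1+\log(1/\eta)/\log K)}\bigl(J^x|E(\eta)|^q\bigr)^\theta.\]
\end{enumerate}
The implied constants depend only on $N,N',m,\alpha,\beta,\theta,q$.
\end{lemma}
\begin{proof}
We prove (b). Part (a) is the same argument with $m=0$ and $\lambda=0$.

Put $\alpha'=(\alpha-q)/(1-q)$, $\beta'=(\beta-q)/(1-q)$, and $\theta'=\theta(1-q)$. The corresponding cost $c'$ satisfies $c(R)=c'(R)^{1-q}|R|^q$, and the corresponding value of $\tau$ is $\tau-q/\sqrt{xy}>\tau_{N'}$. Let $\delta$ be given by Theorem~\ref{dense} for these parameters. Put
\[\delta_1=1-\Bigl(1-\frac\delta{2m}\Bigr)^{\alpha'\theta'},\qquad \lambda=\frac{2\ln(2/\delta_1)}{\ln K}.\]

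Replace $\pi$ by its restriction to $E(K\eta)$. For a rectangle $R$ with row set $A'$, let $\vol(R)$ be the product over $i$ of the volumes of the $\eta$-neighborhoods of $\conv(\pm v_i(A'))$. Fix $j$. Among the rectangles in $A_j\times B'$ of positive mass, choose $R$ to maximize
\[\Psi(R)=\frac{\pi(R)}{c'(R)^{\theta'}\,|R\cap E(\eta)|^{\theta q}\,\zeta(R)^{1-\theta}\,\vol(R)^\lambda}.\]
Condition all measures on $R$. By maximality and the monotonicity of volume, the conditioned $\pi$ is bounded on subrectangles by $c'^{\theta'}\zeta_1^{\theta q}\zeta_2^{1-\theta}$, for two probability measures $\zeta_1,\zeta_2$. By the weighted AM--GM inequality it is $(\theta',1)$-rich for the cost $c'$. Thus $|R\cap E|\ge\delta|R|$.

We claim that for every column $b$ of $R$ and every $i$, the rows with $|\ip{v_i(a)}b|\le\eta$ have relative measure less than $\delta/(2m)$. Otherwise, let $R'$ be the subrectangle on those rows. Richness, applied to the other rows, gives $\pi(R')\ge\delta_1\pi(R)$. By maximality, the column $b$ has positive mass in $R$, so some row of $R$ has $|\ip{v_i(a)}b|>K\eta$. On the other hand, the $i$-th body of $R'$ lies in $\{|\ip\cdot b|\le3\eta\}$. A central slab that occupies a fraction $t$ of the width of a symmetric convex body contains at most a fraction $Nt$ of its volume. Hence $\vol(R')/\vol(R)\le3N/K\le K^{-1/2}$, and $\Psi(R')\ge2\Psi(R)$, a contradiction.

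It follows that $|R\cap E(\eta)|\ge\delta|R|/2$, and so $\Psi(R)=O(L\vol(R)^{-\lambda})$. Any two values of $\vol$ differ by a factor of at most $(3/\eta)^{mN}$. Up to the factor in the statement, the inequality $\Psi(A_j\times B')\le\Psi(R)$ therefore bounds $\pi(A_j\times B')$ by
\[\mu(A_j)^{\theta(\alpha-q)}\,|E(\eta)\cap(A_j\times B')|^{\theta q}\,\zeta(A_j\times B')^{1-\theta}.\]
The three exponents sum to $1-\theta x$. Summing over $j$ by H\"older's inequality completes the proof.
\end{proof}

Theorem~\ref{dense} implies Theorem~\ref{cover}. By linear programming duality, the least cost of a fractional cover of $Z$ is the largest mass of a $(1,1)$-rich measure on $Z$. This is $O(|Z|^q)$ by Lemma~\ref{split}(a) with $N'=N$ and $J=1$. Greedy rounding for set cover loses a logarithmic factor.

\para{The Base Case} Let $N\le2$. Splitting by the signs of $a_1$ and $b_2$ gives at most nine rectangles. On each, $Z$ has the form $\{f(a)<g(b)\}$, so the neighborhoods of the rows are nested. Each part of $Z$ is then covered by one set of rows and one set of columns, both of measure at most $\sqrt{|Z|}$. Richness gives $1\le18|Z|^{\theta\min(\alpha,\beta)/2}$, as required.

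\para{The Inductive Step} From now on $N\ge3$, and Theorem~\ref{dense} holds for smaller ranks. Since $\tau>1$, we have $\alpha+\beta>1$. For $1\le k<N$, put $\Delta=\tau-\tau_{N-k}$. Then
\[2k<(\tau+\sqrt2)^2-(\tau+\sqrt2-\Delta)^2\le2\Delta\tau+2,\]
so $\Delta>(k-1)/\tau$. We can therefore apply Lemma~\ref{split} with $N'=N-k$ and a fixed exponent $q_k<1$ satisfying
\begin{equation}\label{qk}
q_k>\frac{(k-1)xy}{\min(\alpha,\beta)}.
\end{equation}
We will always form the groups $A_j$ by sampling. If each row is \emph{served}, in some specified sense, by a set of columns of measure at least $p$, then $J$ random columns leave unserved a set of rows of expected measure at most $e^{-pJ}$.

\subsection{A Limit Counterexample}\label{limit}

Suppose that Theorem~\ref{dense} fails for $N$. Take an ultraproduct of counterexamples with $|Z|\to0$. We use transfer, countable saturation, and Loeb measure with its Fubini theorem (see~\cite{AFHL}). Vectors now have hyperreal coordinates. Rectangles and chosen functions are internal, and measurable sets are approximated by internal ones when needed. A set is \emph{null} if its Loeb measure is zero. For pairs, ``almost every'' refers to $\mu\times\nu$ unless $\pi$ is named. Integer parameters are standard.

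We obtain a \emph{counterexample}: an internal instance in which $Z$ is null and supports a $(\theta,L)$-rich probability measure $\pi$ with $L$ finite.

\para{Restriction} Let $E$ be an internal set of positive $\pi$-measure, and put $\gamma=\pi(E)/4$. Starting from $\pi|_E$, repeatedly delete any row with remaining mass below $\gamma\mu(a)$ and any column with remaining mass below $\gamma\nu(b)$. At least half of the mass survives. Normalize it, and replace $\mu$ and $\nu$ by its marginals.

On the surviving rows and columns, the old measures are at most a finite multiple of the new ones. Conversely, old null sets remain null by richness. The result is therefore again a counterexample, with the same null sets. We call this \emph{restricting to $E$}. In particular, we assume that $\mu$ and $\nu$ are the marginals of $\pi$, and we write $\pi_a$ for the distribution of $b$ given $a$.

\para{Frames} An invertible matrix $F$ defines a \emph{frame}, in which the columns are $Fb/|Fb|$ and the rows are $F^{-\mathsf T}a/|F^{-\mathsf T}a|$. This does not change $Z$. A \emph{slab of width $\eta$} is a set $\{v:|\ip zv|\le\eta\}$ with $|z|=1$. By Lemma~\ref{split}(a), no rectangle carries a matrix of rank less than $N$ whose negative set is null and has positive $\pi$-measure. In particular, the columns in any hyperplane through the origin form a null set.

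\begin{lemma}\label{thin}
In any frame, suppose that $M\ge20\eta$ almost everywhere on $A'\times B'$, and that $A'$ or $B'$ lies in a slab of width $\eta$. Then $A'\times B'$ is $\pi$-null.
\end{lemma}
\begin{proof}
Say that $B'$ lies in the slab with normal $z$. We may assume that $\eta\le1/20$. After a finite subdivision, the rows and columns are within $1/10$ of unit vectors $a_*$ and $b_*$, respectively. Choose the sign of $z$ so that $\ip z{a_*}\ge0$, and put $z'=z+2\eta b_*$ and $f=a_*+z/2$. Then $0\le\ip{z'}b\le3\eta$, $0\le\ip af\le3/2$, and $\ip{z'}f\ge1/4$. The matrix
\[M'(a,b)=\Bigl\langle a,\ b-\frac{\ip{z'}b}{\ip{z'}f}f\Bigr\rangle\]
has rank less than $N$ and lies between $M-18\eta$ and $M$. Its negative set is null and contains the support of $\pi$ in the rectangle.
\end{proof}

The coordinates may involve many incomparable scales. The next lemma selects the relevant one.

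\begin{lemma}\label{scale}
After a restriction and a change of frame, there are positive hyperreals $\eta_1\le1/4$ and $\eta_{i+1}\le\eta_i^2$ with the following properties. Call a number \emph{visible} if it is at least some $\eta_i$, and \emph{negligible} if its absolute value is below every $\eta_i$.
\begin{enumerate}
\item[(V)] Almost every entry of $M$ is visible.
\item[(H)] A set of rows or columns in a slab of negligible width is null.
\item[(K)] If a rectangle $R$ has positive $\pi$-measure and $\eta$ is visible, then $R\cap\{M<\eta\}$ is not null.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a measurable set $B'$ \emph{invariant} if, for some measurable $A'$, the conditions $a\in A'$ and $b\in B'$ agree $\pi$-almost everywhere. These sets form a $\sigma$-algebra. It has an atom $B_0$, because by~\eqref{pack} a partition into $J$ invariant sets of equal measure forces $1\le LJ^{(1-\alpha-\beta)\theta}$. We may take $B_0$ to be internal.

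Call a set \emph{$\eta$-diffuse} if its intersection with every slab of width $\eta$ is null. We prove three claims for positive infinitesimal $\eta$.

\emph{Claim 1. If a non-null subset of $B_0$ is $\eta$-diffuse, then $B_0$ is $\eta^2$-diffuse in the same frame.}
If $B'$ is $\eta$-diffuse, then $M>\eta$ almost everywhere on $A\times B'$. By Lemma~\ref{thin}, each set $\{a:\pi_a(B')\ge1/j\}$ is $\eta/20$-diffuse. The same holds with rows and columns exchanged. So the essential union of all column sets that are $\gamma\eta$-diffuse for some real $\gamma>0$ is invariant. It therefore contains $B_0$.

\emph{Claim 2. A non-null $\eta$-diffuse set has, for each $j$, a non-null subset that is $\eta^{1/j}$-diffuse in some frame.}
For every non-null subset $B'$, the body $\conv(\pm B')$ lies between the balls of radii $\eta$ and $1$. Thus the logarithm of its volume to the base $\eta$ has standard part in $[0,N]$. Choose $B'$ for which this is within $1/(2j)$ of the supremum. By John's theorem, a linear map puts the body between the balls of radii $1/\sqrt N$ and $1$. In the resulting frame, the part of $B'$ in a slab of width $\eta^{1/j}$ spans only an $O(\eta^{1/j})$ fraction of the volume. That part is therefore null.

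\emph{Claim 3. There is one frame in which $B_0$ is $\eta^4$-diffuse whenever it is $\eta$-diffuse in any frame.}
Let $w(F)$ be the least width, in frame $F$, of a slab containing half of $B_0$. Choose coordinates so that the identity maximizes $w$ up to a factor of two. Suppose that $B_0$ is $\eta$-diffuse in frame $F$, where $\|F\|=1$ and the least singular value is $\sigma$. Then $w(I)>\eta/2$, so $|Fb|>\eta/2$ on half of $B_0$. In frame $F$, these columns lie in a slab of width $2\sigma/\eta$, so $\sigma>\eta^2/2$. For any unit vector $z$, we now have $|\ip zb|=|\ip{F^{-\mathsf T}z}{Fb}|>\eta\sigma>\eta^4$ almost everywhere on $B_0$.

Fix the frame of Claim~3. Let $w_i>0$ be the least width of a slab containing a $1/i$ fraction of $B_0$, and put $\eta_i=(w_i/2)^{2^i}$. No non-null subset of $B_0$ is $\eta_i$-diffuse. If $\eta_i$ is not infinitesimal, this holds because finitely many slabs cover the sphere. Otherwise, Claims 2, 1, and 3 would make $B_0$ $\sqrt{w_i/2}$-diffuse, contrary to the definition of $w_i$.

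Restrict to $A\times B_0$. Property (V) follows from the definition of $w_i$, and (H) follows from (V) and Lemma~\ref{thin}. For visible $\eta$, an exhaustion argument covers almost all columns by countably many slabs of width $\eta/20$. Lemma~\ref{thin} then gives (K).
\end{proof}

Products of visible numbers are visible, as are positive reals. After one more restriction and a rescaling, there are unit vectors $o,o'$ such that
\[\ip ao=\ip{o'}b=1,\qquad 1\le|a|,|b|\le2\]
for all rows and columns. Subtracting a multiple of $o$ from the columns then shifts the entries without increasing the rank. Properties (V), (H), and (K) persist under restriction.

\subsection{Local Dimension}\label{local}

Let $u$ be the largest integer for which there are a non-null set of columns and a visible $\kappa\le1$ such that the $\kappa$-neighborhood of every $(u-1)$-dimensional subspace is null in that set. By (K), we have $1\le u<N$. Restrict to that set. Then do the same for the rows, obtaining an integer $u'$. The lemmas of this subsection also hold with rows and columns exchanged, and after any further restriction. We measure the distance between subspaces by $\|P_U-P_{U'}\|$.

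\begin{lemma}\label{hull}
There is an internal assignment of $u$-dimensional subspaces $U(b)$ such that:
\begin{enumerate}
\item[(a)] Almost every $b$ is at negligible distance from $U(b)$.
\item[(b)] For each visible $\eta$, almost all columns are covered by countably many sets on which $U(b)$ varies by at most $\eta$.
\item[(c)] For each visible $\eta$ and each $z$, almost every $b$ satisfies $|\ip zb|\ge\frac\kappa2|P_{U(b)}z|-\eta|z|$.
\end{enumerate}
\end{lemma}
\begin{proof}
By maximality of $u$ and exhaustion, almost all columns are covered by countably many sets, each within $\eta_i$ of a $u$-dimensional subspace. This defines countably-valued maps $U_i(b)$. If a set is within $\eta\le\kappa/2$ of $U$, and $P_Uz\ne0$, then for almost every $b$ in it $P_Ub$ is at distance at least $\kappa/2$ from $U\cap z^\perp$. This gives the inequality in (c) with $U$ in place of $U(b)$.

Taking $z$ orthogonal to a second such subspace shows that $U_i$ and $U_j$ differ by at most $4\eta_i/\kappa$ almost everywhere, for large $i\le j$. Truncate $U_i$ to finitely many values outside a set of measure $2^{-i}$. Saturation and Borel--Cantelli give an internal $U$ such that, for almost every $b$, the subspace $U(b)$ is within $4\eta_i/\kappa$ of $U_i(b)$ for all large $i$. The three properties follow.
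\end{proof}

For a visible $\varrho\le1/2$, define
\[G_i(a)=-\ln\nu\{b:|M(a,b)|\le\varrho^i\}.\]

\begin{lemma}\label{growth}
For almost every row, all $G_i(a)$ are finite, and $G_i(a)\le e^{o(i)}$ as $i\to\infty$.
\end{lemma}
\begin{proof}
We first show that if $b,b'$ are drawn independently from $\pi_a$ for a random row $a$, then almost surely $U(b)$ and $U(b')$ are at visible distance. Otherwise, there are a negligible $\eta>0$ and an internal choice of $b'(a)$ such that $U(b)$ is within $\eta$ of $U(b'(a))$ with positive $\pi$-probability. Cut the space of projection matrices by a randomly shifted grid of mesh $\sqrt\eta$. For some shift, the two subspaces lie in the same cell with positive probability. The cells define an internal family of rectangles $A_t\times B_t$ with disjoint row sets, disjoint column sets, and positive total mass. Each $B_t$ is null by (H). Thus $\sum_tc(A_t\times B_t)\le\max_t\nu(B_t)^{\alpha+\beta-1}$ is infinitesimal, contradicting~\eqref{pack}.

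It now suffices to fix a visible $\eta\le1$ and to consider the rows for which this distance is at least $\eta$ with positive probability. Decreasing $\varrho$ only increases $G_i$, so assume that $\varrho\le\kappa\eta/20$. Fix $j\ge1$, and cover the columns as in Lemma~\ref{hull}(b) with variation $\varrho^{j+3}$. Almost every row under consideration gives positive mass to two of the sets, $B_1$ and $B_2$, whose subspaces are at least $\eta/2$ apart. Fix these two sets. After deleting null sets, Lemma~\ref{hull} gives a unit vector $f$ with
\[|\ip fb|\ge\varrho\ \text{ on }B_1,\qquad|\ip fb|\le3\varrho^{j+3}\ \text{ on }B_2.\]
Define $G_i^1$ and $G_i^2$ like $G_i$, counting only columns of $B_1$ and $B_2$, respectively. By (K), they are finite for almost every row that gives positive mass to both sets.

For integers $g\ge i\ge2$, let $X$ be the set of rows with $G_i^1\le g$ and $G_{i+j}^2\ge3g/q_1$. Say that $b_0\in B_1$ serves $a$ if $|M(a,b_0)|\le\varrho^i$, and sample $\lceil e^{2g}\rceil$ columns. For a served row, put
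\[\tilde a=a-\frac{\ip a{b_0}}{\ip f{b_0}}f\in b_0^\perp,\qquad M'(a,b)=\ip{\tilde a}{b-\varrho^{i+j+1}o}.\]
Here $|\tilde a-a|\le\varrho^{i-1}$, and $|\ip{\tilde a-a}b|\le3\varrho^{i+j+2}$ on $B_2$. So on $B_2$, $M<0$ implies $M'<0$, which implies $M<\varrho^{i+j}$. Lemma~\ref{split}(a) gives $\pi(X\times B_2)=O(e^{-\theta g})$.

This bound is summable over $g\ge i\ge2$. By Borel--Cantelli, almost every row under consideration satisfies
\[G_{i+j}^2\le\frac3{q_1}\bigl(\max(G_i^1,i)+1\bigr)\]
for all large $i$. The same holds with $B_1$ and $B_2$ exchanged. Since $G_i\le G^1_i$, we get $\limsup_i\frac1i\ln G_i\le\frac1j\ln(4/q_1)$, and $j$ was arbitrary.
\end{proof}

\begin{lemma}\label{smallu}
We have $(u-1)y<\alpha$ and $(u'-1)x<\beta$.
\end{lemma}
\begin{proof}
Suppose that $(u-1)y\ge\alpha$. By~\eqref{qk}, there is a real $\eps\in(0,1)$ with $q_u>(1+2\eps)x$. Take a large integer $g_0$. By (V), we can choose a visible $\varrho\le\kappa/400$ such that $G_1\ge g_0$ on three quarters of the rows. By Lemma~\ref{growth}, for almost every such row the indices with $G_{i+1}>(1+\eps)G_i$ have density zero. So for some $i$, half of the rows satisfy $G_i\ge g_0$ and $G_{i+1}\le(1+\eps)G_i$. Let $X_g$ consist of those with $\lfloor G_i\rfloor=g$.

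Say that $b_0$ serves $a$ if $|M(a,b_0)|\le\varrho^{i+1}$, and sample $\lceil e^{(1+2\eps)g}\rceil$ columns. By Lemma~\ref{hull}(c), a served row almost surely has $|P_{U(b_0)}a|\le\varrho^i/100$. Put
\[M'(a,b)=\ip{a-P_{U(b_0)}a}{b-\varrho^io/2}.\]
This has rank at most $N-u$ on each group. Also, $M<0$ implies $M'<0$, which implies $M<\varrho^i$. Lemma~\ref{split}(a) gives
\[\mu(X_g)\le\exp(-e^{\eps g-2})+O\bigl(e^{\theta g((1+2\eps)x-q_u)}\bigr).\]
For large $g_0$, the sum over $g\ge g_0$ is less than $1/2$, a contradiction. The second claim is symmetric.
\end{proof}

\begin{lemma}\label{cells}
For every real $\gamma>0$ and visible $\eta$, the columns can be partitioned into finitely many cells $\omega$, each contained in a polytope $Q_\omega$ with $O_N(1)$ vertices, with the following property. Let $h(a)$ be any internal function with $|h(a)|\le3$, and let $\omega(b)$ be the cell of $b$. With $\pi$-probability at least $1-\gamma$, if $\ip{h(a)}b\ge\eta$ then $h(a)$ is positive on all of $Q_{\omega(b)}$.
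\end{lemma}
\begin{proof}
Outside a set of measure $\gamma/2$, the columns lie in finitely many sets, each within $\eta/(10N)$ of an affine flat of dimension $u-1$. Here we use Lemma~\ref{hull} and $\ip{o'}b=1$. The leftover columns form one cell, with any enclosing simplex.

Project each of the other sets onto its flat, and apply the partition theorem with parameter $r$. Obtain $Q_\omega$ by adding a cube of half-side $\eta/(10N)$ to the polytope of the class. If the implication fails, then the hyperplane $\ip{h(a)}\cdot=\eta/2$ crosses that polytope. This cannot happen if $u=1$. Otherwise, let $A_\omega$ be the set of rows whose hyperplanes cross it. Then $\sum_\omega\mu(A_\omega)=O(r^{1-1/(u-1)})$, so by concavity
\[\sum_\omega c(A_\omega\times\omega)=O\bigl(r^{\,y-\alpha/(u-1)}\bigr).\]
This tends to zero by Lemma~\ref{smallu}, uniformly in $h$. Now apply~\eqref{pack}.
\end{proof}

We record two consequences. First,
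\begin{equation}\label{zero}
M(a,b)\text{ is negligible for $\pi$-almost every pair}.
\end{equation}
Indeed, take $h(a)=-a$, and note that only a null set of rows can be negative on a whole non-null cell. Second, apply the lemma for rows with $h(b)=\eta o\pm b$. For each real $\gamma>0$ and visible $\eta\le1$, this gives a finite partition of the rows such that
\begin{equation}\label{cont}
\text{with $\pi$-probability at least $1-\gamma$,}\quad|M(a',b)|<\eta\ \text{ for all $a'$ in the cell of $a$}.
\end{equation}

\subsection{Spans of Neighborhoods}\label{spans}

Choose internal subspaces $V(a)$, of the least possible common dimension, such that $b$ is at negligible distance from $V(a)$ with positive $\pi$-probability. Restrict so that this holds on the whole support of $\pi$. Let $k_A$ be the codimension of $V(a)$. By~\eqref{zero}, we have $1\le k_A<N$. In the same way, obtain subspaces $V(b)$ of codimension $k_B$, such that $a$ is at negligible distance from $V(b)$ on the support of $\pi$.

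By symmetry, assume that $(k_A-1)x/\beta\le(k_B-1)y/\alpha$. By~\eqref{qk}, we can fix a real number $\ell$ with
\begin{equation}\label{ell}
\ell>k_A-1,\qquad q_{k_B}>\ell x^2/\beta.
\end{equation}
We will partition the rows as if they had dimension $\ell$, and group them by the subspaces $V(b)$.

The minimality of $V(a)$ persists under restriction, and implies non-concentration:
\begin{enumerate}
\item[(N)] For each real $\gamma>0$ there is a visible $\eta$ such that, for all rows outside a set of measure $\gamma$, every unit vector $v\in V(a)$ satisfies $\pi_a\{|\ip vb|\le\eta\}\le\gamma$.
\end{enumerate}
Otherwise, saturation gives unit vectors $v(a)\in V(a)$ for which $\ip{v(a)}b$ is negligible with probability at least $\gamma^2$. Then $V(a)\cap v(a)^\perp$ contradicts minimality.

Put $D(a',a)=|P_{V(a)}a'|$. For $(a,b)$ in the support of $\pi$, we have $|M(a',b)|\le2D(a',a)$ up to a negligible error. By (V), the number $D(a',a)$ is visible for almost every pair of rows. By~\eqref{zero} and (N), the number $D(a,a)$ is negligible almost everywhere, and after a restriction it is negligible everywhere.

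For a unit vector $v\in V(a)$, the vector $v-\ip voa$ lies in $o^\perp$, has norm at most $3$, and projects onto $v$ up to a negligible error. Fix an orthonormal basis of $o^\perp$. By Cauchy--Binet, some $N-k_A$ of its vectors span a subspace $Y$ on which $|P_{V(a)}h|=\Omega_N(|h|)$. Restrict so that $Y$ is the same for all rows. Then (N) and Lemma~\ref{cells}, applied to $h$ and $-h$, give:
\begin{enumerate}
\item[(F)] For each real $\gamma>0$, the cells $\omega$ and polytopes $Q_\omega$ can be chosen so that, for all rows $a$ outside a set of measure $\gamma$, every nonzero $h\in Y$ has a zero on $Q_{\omega(b)}$ with $\pi_a$-probability at most $\gamma$.
\end{enumerate}
(The bound holds for all $h$ at once because the lemma may be applied to the worst $h(a)$ for each row.)

\para{One Partitioning Step} The projections $\bar a=P_{Y^\perp}a$ lie in an affine flat of dimension $k_A-1$. Let $C$ be a non-null set of rows, with conditional measure $\mu_C$. Single rows are null by (H). So the partition theorem divides $C$ into at most $r$ \emph{classes} of relative measure at most $3/r$, such that each hyperplane of the flat crosses $O(r^{1-1/\ell})$ of them.

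Fix a real $\gamma_1>0$. Let $n_1$ be such that a sample of size $n_1$ is a $\gamma_1$-net for open halfspaces with probability at least $3/4$. A \emph{circuit vector} of such a sample $S$ is a nonzero vector $a-\sum_it_ia_i\in Y$, where $a,a_i\in S$ and the $\bar a_i$ form a basis for the span of the projections of $S$. There are at most $n_12^{n_1}$ of them. Call $S$ \emph{calm for $\omega$} if no circuit vector has a zero on $Q_\omega$. Call $C$ calm for $\omega$ if a sample from $\mu_C$ is calm with probability at least $3/4$.

The next lemma shows that small sublevel sets of a column behave like hyperplanes in the flat.

\begin{lemma}\label{step}
If $C$ is calm for $\omega$, there is a set $X_{C,\omega}\subseteq C$ of relative measure $O(2^r\gamma_1)$ with the following property. For any $b\in\omega$ and any $\eta$, if $\{a\in C:M(a,b)<\eta\}$ has relative measure at most $1/(4n_1)$, then its part outside $X_{C,\omega}$ meets $O(r^{1-1/\ell})$ classes. The implied constants depend only on $N$.
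\end{lemma}
\begin{proof}
Define the \emph{cap} of a vector $z$ to be $\{a\in C:\ip az<0\}$. The set in question is the cap of $z=b-\eta o$, and $P_Yz=P_Yb$. Let $W$ be the set of projections onto $Y$ of the vertices of $Q_\omega$.

We first cover this cap by caps of relative measure at most $\gamma_1$ whose vectors project into $W$. By a union bound, some sample $S$ is calm, is a $\gamma_1$-net, and avoids the cap. For $\xi\in Y$, consider the polyhedron
\[\Pi(\xi)=\{z':P_Yz'=\xi,\ \ip a{z'}\ge0\text{ for all }a\in S\}.\]
Let $H$ be the span of the projections $\bar a$ of $S$. For each $\sigma\subseteq S$ whose projections form a basis of $H$, let $z_\sigma(\xi)$ be the vector in $\xi+H$ orthogonal to $\sigma$. It is linear in $\xi$. The polyhedron $\Pi(\xi)$ is the sum of $\Pi(0)$ and the convex hull of the feasible vectors $z_\sigma(\xi)$.

For $a\in S$, we have $\ip a{z_\sigma(\xi)}=\ip h\xi$, where $h$ is zero or a circuit vector. Since $S$ is calm, the same sets $\sigma$ are feasible for every $\xi\in\conv W$. By linearity, $z\in\Pi(P_Yb)$ is a convex combination of vectors $z_w\in\Pi(w)$ with $w\in W$. Their caps cover the cap of $z$. Each of them avoids $S$, so has relative measure at most $\gamma_1$.

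Now fix $w\in W$. Let $\mathcal Z$ contain one vector $z$ with $P_Yz=w$ for each cap of relative measure at most $\gamma_1$ that such a vector defines. Choose a row $c_i$ in each class. For each set $\mathcal I$ of classes, consider the game on $\mathcal Z$ with the antisymmetric payoff $\sum_{i\in\mathcal I}\operatorname{sign}\ip{c_i}{z-z'}$. (Such games are also used to find dominating sets in majority tournaments~\cite{ABKKW}.) By the minimax theorem, there is a distribution of $z'$ such that, for every $z$, the inequality $\ip{c_i}{z-z'}\ge0$ holds for at least half of the $i\in\mathcal I$ in expectation. Put a row in $X_{C,\omega}$ if it lies in the cap of $z'$ with probability at least $1/4$. By Markov's inequality, this adds relative measure at most $4\gamma_1$ for each $w$ and $\mathcal I$.

Suppose that the cap of $z\in\mathcal Z$ contains a row $a_i\notin X_{C,\omega}$ from each class $i\in\mathcal I$. Then $\ip{a_i}{z-z'}<0$ with probability at least $3/4$. So for some $z'$, at least a quarter of the $i\in\mathcal I$ satisfy
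\[\ip{a_i}{z-z'}<0\le\ip{c_i}{z-z'}.\]
Since $z-z'\perp Y$, these are values of an affine function at $\bar a_i$ and $\bar c_i$. A slight shift of its zero set crosses all of these classes. Hence $|\mathcal I|=O(r^{1-1/\ell})$, and summing over $w\in W$ completes the proof.
\end{proof}

\subsection{A Partition Tree}\label{tree}

We choose parameters in the following order. By~\eqref{ell}, there is a real $\eps\in(0,1/100)$ with
\begin{equation}\label{slack}
(1-3\eps)\,q_{k_B}/\ell>(1+2\eps)\,x^2/\beta.
\end{equation}
Take $r$ large in terms of $N,\eps,\ell$. Take $\gamma_1$ so small that $\mu_C(X_{C,\omega})\le\eps^4$ in Lemma~\ref{step}; this fixes $n_1$. Put $X_{C,\omega}=\emptyset$ when $C$ is not calm for $\omega$. Take the cells $\omega$ from (F) with $\gamma=\eps^2/(4n_12^{n_1})$. Finally, let $n_2$ be such that a sample of size $n_2$ is an $\eps/(8n_1)$-net for slabs with probability at least $3/4$, and put $\gamma_2=1/(4n_2)$.

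\para{Construction} Divide the rows into finitely many \emph{roots}, so that on each root the distribution of $\omega(b)$ under $\pi_a$ is within $\eps^2$, in total variation, of a fixed distribution $\bar\pi$. For a node $C$ within that root, let
\[X_C=\bigl\{a\in C:\bar\pi\{\omega:a\in X_{C,\omega}\}>\eps^2\bigr\}.\]
By Markov's inequality, $\mu_C(X_C)\le\eps^2$.

Enumerate as $S_0,S_1,\dots$ the cells of the partitions in~\eqref{cont}, for $\eta=\eta_j$ and $\gamma=2^{-j}$ with $j\ge1$. The children of a node $C$ at depth $t$ are its classes, further split by $X_C$ and by $S_t$. We discard null nodes. Each node has at most $4r$ children. Let $C_t(a)$ be the node at depth $t$ containing $a$. Call level $t$ \emph{bad} for $(a,\omega)$ if $C_t(a)$ is not calm for $\omega$, or if $a\in X_{C_t(a),\omega}$.

\para{Stopping Times} For a visible $\varrho$, define
\[T_i(a)=\min\bigl\{t:\ \mu_{C_t(a)}\{a':D(a',a)\le\varrho^i\}\ge\gamma_2\bigr\}.\]
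This is nondecreasing in $i$. It is finite almost everywhere: by~\eqref{cont} and (N), one of the enumerated partitions has $D(\cdot,a)\le\varrho^i$ on the whole cell of $a$, outside a set of rows of arbitrarily small measure.

Given an integer $T_0$, call a row $a$ \emph{regular} if:
\begin{enumerate}
\item the conclusion of (F) holds for $a$;
\item for each $T\ge T_0$, we have $a\in X_{C_t(a)}$ for at most $2\eps^2T$ levels $t<T$;
\item every unit vector $v\in V(a)$ satisfies $\pi_a\{|\ip vb|\le2\varrho\}\le\gamma_2$;
\item $T_1(a)\ge T_0$, and every $T_i(a)$ is finite.
\end{enumerate}
If $T_0$ is large and $\varrho$ is then chosen small enough, the regular rows have measure at least $0.9$. For the second condition, use Azuma's inequality: the event $a\in X_{C_t(a)}$ is determined at depth $t+1$, and has conditional probability at most $\eps^2$. For the third, use (N). For the fourth, use that $D$ is visible almost everywhere. All implied constants below are independent of $T_0$ and $\varrho$, and of the indices $i,j,T$.

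\begin{lemma}\label{proxy}
Let $1\le k<N$ and $j\ge\max(2,i/\sqrt T)$. Let $X$ be a set of regular rows with $T_i(a)=T$. Suppose that each $a\in X$ has a \emph{proxy} $a'\in C_T(a)$ such that $D(a',a)\le\varrho^{i+j}$, and such that $a'$ is within $\varrho^{i+j}$ of one of $J$ given subspaces of codimension $k$. Then
\[\mu(X)\le2^{O(\sqrt T)}\bigl(J^x\,r^{-(1-3\eps)Tq_k/\ell}\bigr)^\theta.\]
\end{lemma}
\begin{proof}
For $a\in X$, let $\lambda_a$ be the average of the measures $\mu_{C_t(a)}$ over $t<T$. By the definition of $T_i$, the set $\{D(\cdot,a)\le\varrho^i\}$ has $\lambda_a$-measure less than $\gamma_2$. So $\lambda_a$ has an $\eps/(8n_1)$-net for slabs, $v_1(a),\dots,v_{n_2}(a)$, that avoids this set. By the third regularity condition, with $\pi_a$-probability at least $3/4$,
\begin{equation}\label{steep}
|\ip{v_h(a)}b|>\varrho^{i+1}\qquad\text{for all }h\le n_2.
\end{equation}

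For $b$ drawn from $\pi_a$, the expected fraction of levels $t<T$ that are bad for $(a',\omega(b))$ is at most $5\eps^2$. Indeed, by (F) and Markov's inequality, each node fails to be calm with probability at most $\eps^2$. Since $a'\in C_T(a)$, we have $a'\in X_{C_t(a)}$ on at most a $2\eps^2$ fraction of the levels. On the other levels, $a'\in X_{C_t(a),\omega(b)}$ has probability at most $2\eps^2$. So with probability at least $3/4$, at most $\eps T$ levels are bad.

There are finitely many cells. Hence, for one cell $\omega$, the pairs in $X\times\omega$ that satisfy~\eqref{steep} and have at most $\eps T$ bad levels carry $\pi$-mass $\Omega(\mu(X))$. Keep only the rows whose proxies have at most $\eps T$ bad levels for this $\omega$.

Let $\tilde a$ be the projection of $a'$ onto its subspace, and define, for $b\in\omega$,
\[M'(a,b)=\ip{\tilde a}{b-10\varrho^{i+j}o},\qquad\eta=20\varrho^{i+j},\qquad K=\varrho^{1-j}/20.\]
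On the support of $\pi$ we have $|\ip{\tilde a}b|\le5\varrho^{i+j}$, so $M'<0$ there. Conversely, $M'(a,b)<0$ implies $M(a',b)<\eta$. In the notation of Lemma~\ref{split}(b), we have $\pi(E(K\eta))=\Omega(\mu(X))$ and $\log(1/\eta)/\log K=O(\sqrt T)$. It remains to show that $|E(\eta)|\le r^{-(1-3\eps)T/\ell}$.

Fix a column $b\in\omega$ for which $\{M(\cdot,b)<0\}$ is null, as almost every column does. Suppose that $(a,b)\in E(\eta)$. The slab $\{|M(\cdot,b)|\le\eta\}$ avoids the net of $a$, so it has $\lambda_a$-measure at most $\eps/(8n_1)$. Thus $\{M(\cdot,b)<\eta\}$ has relative measure at most $1/(4n_1)$ in $C_t(a)$ for all but $\eps T$ levels.

So at all but $2\eps T$ levels, Lemma~\ref{step} places $a'$, and hence $a$, in one of $O(r^{1-1/\ell})$ classes determined by $b$ and the node. These classes have total relative measure $O(r^{-1/\ell})$. There are at most $2^T$ choices for the set of exceptional levels. The rows $a$ with $(a,b)\in E(\eta)$ therefore have measure at most
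\[2^T\bigl(O(r^{-1/\ell})\bigr)^{(1-2\eps)T}\le\tfrac12r^{-(1-3\eps)T/\ell},\]
because $r$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dense}]
We derive a contradiction by applying Lemma~\ref{proxy} in two ways. Put $\eps'=\ln(1+\eps)/100$, and let $I$ be a large integer. By Lemma~\ref{growth}, the regular rows with $G_{I+2}\le e^{\eps'I}$ have measure at least $0.8$. We divide them into two cases.

\para{Case 1: $T_I(a)\ge e^{2\eps'I}$} Consider the rows with a given value $T=T_I(a)$. They have $G_{I+2}\le\sqrt T$. Say that $b_0$ serves $a$ if $|M(a,b_0)|\le\varrho^{I+2}$. Then $J=\lceil Te^{\sqrt T}\rceil$ columns serve all of these rows except a set of measure $e^{-T}$. Apply Lemma~\ref{proxy} with $a'=a$, the subspaces $b_0^\perp$, and $(i,j,k)=(I,2,1)$. The served rows have measure $2^{-\Omega(T)}$. Summing over $T$, this case has measure less than $0.1$ when $I$ is large.

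\para{Case 2: $T_I(a)<e^{2\eps'I}$} For $1\le i\le I$, put $j=2+\lceil I/\sqrt{T_i(a)}\,\rceil$. Call $i$ \emph{good} for $a$ if $T_{i+j}(a)\le(1+\eps)T_i(a)$. Group the indices into intervals by the value $h=\lfloor\log_{1+\eps}T_i(a)\rfloor$. There are at most $1+I/50$ intervals. In each, only the last $3+I(1+\eps)^{-h/2}$ indices can fail to be good. The number of such indices is therefore at most
\[3+\frac{3I}{50}+O\Bigl(\frac I{\eps\sqrt{T_0}}\Bigr)\le\frac I2.\]
Hence one index $i$ is good for a set of rows of measure at least $0.35$.

Among these rows, fix the values $T=T_i(a)$ and $T'=T_{i+j}(a)$, so that $T\le T'\le(1+\eps)T$. Let $n_3=O((4r)^{T'})$ be the number of nodes at depth $T'$, and put
\[p=(2^{-T}n_3^{-x})^{1/\beta}.\]
Call such a node $C$ \emph{deficient} if $\pi(C\times B')\ge\gamma_2\mu(C)$ for some $B'$ with $\nu(B')\le p$. By~\eqref{pack}, the deficient nodes have total measure at most $L(n_3^xp^\beta)^\theta/\gamma_2=O(2^{-\theta T})$.

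Say that $b_0$ serves $a$ if there is an $a'\in C_{T'}(a)$ with $D(a',a)\le\varrho^{i+j}$ and $\pi(a',b_0)>0$. Such an $a'$ is at negligible distance from $V(b_0)$, so it is a proxy for $a$. By the definition of $T'$, the columns that serve $a$ receive mass at least $\gamma_2\mu(C_{T'}(a))$ from this node. Unless the node is deficient, they therefore have measure greater than $p$. Since $r$ is large,
\[J=\lceil T/p\rceil=O\bigl(r^{(1+2\eps)Tx/\beta}\bigr)\]
columns serve all the rows under consideration except a set of measure $2^{-\Omega(T)}$.

By Lemma~\ref{proxy} with $k=k_B$, and by~\eqref{slack}, the served rows also have measure $2^{-\Omega(T)}$. Summing over $T\ge T_0$ and $T'\le(1+\eps)T$ gives less than $0.35$ when $T_0$ is large. This is a contradiction.
\end{proof}

\section{Conclusion}\label{concl}

We have shown that EMST can be solved in logarithmic depth with work exponent $2-(\sqrt2+o(1))/\sqrt d$, and that the same holds for \hdb{} once the nearest-neighbor lists are known. The constant $\sqrt2$ is optimal unless the classical exponent for Hopcroft's problem can be improved. We have not determined the exact exponent in any individual dimension, and we do not improve the known work for $d\le4$. In particular, it remains open whether the exponent for real inputs in five and six dimensions is $4/3$.

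\end{document}
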